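\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\title{Hearing the Hyperbolic Space Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

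In 1959 Huber \cite{Hu} proved that the Laplace spectrum of a closed orientable hyperbolic surface determines the
lengths of its closed geodesics, with their multiplicities. Almost fifty years later Doyle and Rossetti \cite{DR}
removed the word `orientable'. They showed that the geodesics of two isospectral hyperbolic surfaces can be matched so as
to respect both length and effect on orientation, and in particular:

\vskip.15cm

{\it One can hear whether a closed hyperbolic surface is orientable.}

\vskip.15cm

For flat manifolds the position is explained by Rossetti and Conway \cite{RC}, in the course of finding all isospectral
platycosms (see also \cite{MRl}). In every dimension the spectrum gives the orientability and the set of lengths, but
the pair Tetra and Didi shows that it need not give the multiplicities. If we listen to $p$-forms instead of functions,
even the orientability can be lost \cite{MRp}. It can also be lost for surfaces with boundary \cite{BW}.

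There remain the hyperbolic manifolds of dimension $d\ge3$. Here a geodesic has a {\it holonomy} in $\Or(d-1)$ as well as
a length. The lengths and holonomies determine the spectrum (cf.\ \cite{Ke}). In the other direction, the trace formula
gives just one real number for each length, namely a sum over the geodesics of that length with weights that depend on
their holonomies. On functions the weights are positive, so that the set of lengths is audible. But the sum does not
display how many terms it has, or what their holonomies are, or whether any of them reverses orientation. This is the
difficulty behind the questions in \cite{LL} on strong isospectrality, and it is why Katz and McReynolds \cite{KM}
need a hypothesis on complex lengths in dimension~3. We show that almost all of this information can be recovered, and
from the forms of any one degree.

\begin{theorem}
Let $M$ and $M'$ be closed hyperbolic manifolds of dimension $d\ge3$ that are isospectral on $p$-forms for one value of
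$p$, $0\le p\le d$. Then:
\begin{itemize}
\item[(i)] $M$ is orientable if and only if $M'$ is.
\end{itemize}
Moreover, unless $2p=d$ and the manifolds are non-orientable:
\begin{itemize}
\item[(ii)] Their primitive closed geodesics can be paired off, those of a pair having the same length and conjugate
holonomies, in such a way that for some $\delta>0$ only $O(e^{(d-1-\delta)L})$ geodesics of length at most $L$ are left
without a partner.
\item[(iii)] Write the two fundamental groups as groups of matrices over a ring $\cO$ of $S$-integers, as in
Section~\ref{geo}. Then modulo any non-zero ideal of $\cO$, each characteristic polynomial occurs with exactly the same
frequency in the two resulting finite groups.
\end{itemize}
\end{theorem}

Each manifold has about $e^{(d-1)L}/((d-1)L)$ primitive geodesics of length at most $L$. So (ii) says that the theorem of
Huber, Doyle and Rossetti holds in every dimension for all but an exponentially small proportion of the geodesics.
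Part (iii) is a partial converse to Sunada's theorem \cite{Su}: every isospectral pair, arithmetic or not, satisfies a form
of his counting condition in all its congruence quotients. Part (i) settles the last case of the following.

\begin{corollary}
Two closed manifolds of constant curvature that are isospectral on functions are either both orientable or both
non-orientable. In dimensions at most $5$, it is enough to assume that one of them has constant curvature.
\end{corollary}

We do not prove that {\it all} the geodesics can be paired off, nor should this be expected, since Bartel and Page \cite{BP}
have found hyperbolic 3-orbifolds that are isospectral on functions but not on 1-forms. The exception in degree $d/2$
arises because orientation-reversing geodesics are then silent, a phenomenon exploited in \cite{GR}.

The idea of the proof is that the numbers given by the trace formula are, after normalization, algebraic, so that we can
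also hear their Galois conjugates. One of these conjugates changes the signs of exactly the orientation-reversing terms.
Galois theory was used to recover the eigenvalues of an element from its length by Reid \cite{Re}, by
Chinburg, Hamilton, Long and Reid \cite{CHLR}, and in great generality by Prasad and Rapinchuk \cite{PR}, from whom we take
the idea of working with `generic' elements. Those papers concern sets of lengths; the new step here is to apply the
Galois group to the weighted sums. Our proof that most geodesics are generic adapts the sieves of
\cite{GN}, \cite{JKZ}, \cite{LM} and \cite{LR}.

\section{Hyperbolic Manifolds and their Geodesics}\label{geo}

All our manifolds are connected, and hyperbolic ones have curvature $-1$. Put $N=d+1$, and regard $\HH^d$ as one sheet of
the hyperboloid $f=-1$, where
$$f=\xi_1^2+\dots+\xi_d^2-\xi_0^2 .$$
Then $M=\G\backslash\HH^d$ and $M'=\G'\backslash\HH^d$, where $\G$ and $\G'$ are groups of $N\times N$ matrices that
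preserve $f$.

\subsection*{The polynomial of a geodesic}
By a {\it geodesic} of $M$ we mean an oriented closed one, possibly described several times. These correspond to the
conjugacy classes of elements $\g\ne1$ of $\G$. Each such $\g$ is the $k$th power of a unique primitive element, and we
write $k=k(\g)$.

If $\g$ has length $\ell$, it has eigenvalues $x=e^{\ell}$ and $x^{-1}$ on the plane spanned by its axis. On the
orthogonal complement it acts by an element $m$ of $\Or(d-1)$, its {\it holonomy}. So its characteristic polynomial is
\begin{equation}\label{poly}
P_\g(T)=(T^2-yT+1)\,H_\g(T),\qquad y=x+x^{-1},\quad H_\g(T)=\det(T-m).
\end{equation}
Two geodesics have the same polynomial just when they have the same length and their holonomies are conjugate in
$\Or(d-1)$.\footnote{For an oriented 3-manifold this means that their complex lengths agree up to complex conjugation.
No more could be asked, since a manifold sounds the same as its mirror image.}
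The {\it sign} of $\g$ is $\e=\det\g=\det m$. It is $+1$ or $-1$ according as $\g$ preserves or reverses orientation.

\subsection*{The number field}
Since $d\ge3$, the group $\G$ is locally rigid, by the theorem of Selberg, Calabi and Weil \cite[Ch.~VI, VII]{Ra}: every
homomorphism from $\G$ to $\Or(f,\R)$ that is close to the inclusion is conjugate to it. These homomorphisms are the real
points of a variety defined over $\Q$, and the points with algebraic coordinates are dense among them. So we may
conjugate $\G$, and likewise $\G'$, to have algebraic entries.

Both groups are finitely generated. We can therefore fix a number field $K\subset\R$ and a positive integer $q_0$ so
that all the entries of {\it both} groups lie in the ring $\cO$ obtained by adjoining $1/q_0$ to the integers of $K$.

\subsection*{Generic geodesics}
Over any field of characteristic other than 2, an orthogonal $N\times N$ matrix $g$ of determinant $\e$ may be forced to
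have some eigenvalues $\pm1$. Its characteristic polynomial is $F_\e R_g$, where $R_g$ has degree $2r$, and $F_\e$ and
$r$ are as follows:
$$
\begin{array}{l@{\qquad}l@{\qquad}l}
d \text{ even}: & F_\e=T-\e, & r=d/2;\\[2pt]
d \text{ odd},\ \e=+1: & F_\e=1, & r=(d+1)/2;\\[2pt]
d \text{ odd},\ \e=-1: & F_\e=T^2-1, & r=(d-1)/2.
\end{array}
$$
For $\g\ne1$ in $\G$ or $\G'$, the polynomial $R_\g$ has coefficients in $\cO$, and both $x$ and $x^{-1}$ are among its
roots. We call $\g$, its geodesic and its polynomial {\it generic} if $R_\g$ is irreducible over $K$. An equivalent
condition is that $x$ should have degree $2r$ over $K$, the largest that its sign allows.

\subsection*{Counting geodesics}
We quote the Chebotarev theorem for closed geodesics \cite{AS}, \cite{PP}. Let $G$ be a finite quotient of $\G$ and $C$
a union of conjugacy classes of $G$. Then the number of primitive geodesics of length at most $L$ whose images lie in $C$
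is asymptotic to
\begin{equation}\label{cheb}
\frac{|C|}{|G|}\,\pi(L),\qquad\text{where}\quad \pi(L)=\frac{e^{(d-1)L}}{(d-1)L}.
\end{equation}
It follows that only $O(e^{(d-1)L/2})$ geodesics of length at most $L$ are not primitive.

\section{What you can hear}\label{hear}

Let $\chi(\g)$ be the trace of $1\oplus m$ on $\Lambda^p\R^d$. Up to sign, it is the coefficient of $T^{d-p}$ in
$(T-1)H_\g(T)$, and also that of $T^p$, since $1\oplus m$ is orthogonal. As explained in the Appendix, the spectrum on
$p$-forms determines for each $L>0$ the number
\begin{equation}\label{W}
W(L)=\sum_{\ell(\g)=L}\frac{\chi(\g)}{k(\g)\,H_\g(x)},\qquad x=e^L,
\end{equation}
the sum being over the geodesics of length $L$. We write $W=W_++W_-$, where $W_\e$ collects the geodesics of sign $\e$,
and use primes for the corresponding quantities of $M'$. Our hypothesis gives $W(L)=W'(L)$ for all $L$, and this is all that
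we shall use of it.

The case $d=3$, $p=0$ shows what to do next. A geodesic whose holonomy is a rotation through $\theta$ has
$$\frac{x}{H_\g(x)}=\frac1{x+x^{-1}-2\cos\theta},$$
while one whose holonomy is a reflection has
$$\frac{x}{H_\g(x)}=\frac1{x-x^{-1}}.$$
The first of these is unchanged when $x$ is replaced by $x^{-1}$, and the second is negated. Of course $x$ is a number,
not a variable, but a field automorphism can make the replacement for us.

\begin{lemma}\label{split}
If $x=e^L$ is algebraic and conjugate over $K$ to $x^{-1}$, then $W_+(L)=W'_+(L)$ and $W_-(L)=W'_-(L)$.
\end{lemma}

\begin{proof}
There is an automorphism $\sigma$ of $K(x)$ over $K$ that takes $x$ to $x^{-1}$, and it fixes $y=x+x^{-1}$.
Let $\g$ be any element of $\G$ or $\G'$ of length $L$. By (\ref{poly}) the coefficients of $H_\g$ lie in $K(y)$, so
$\sigma$ fixes them, and therefore fixes $\chi(\g)$. Since $m^{-1}$ is the transpose of $m$, we have
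$$\sigma\big(H_\g(x)\big)=\det(x^{-1}-m)=\det(-x^{-1}m)\det(x-m^{-1})=\e\,(-x)^{1-d}H_\g(x).$$
The numbers $k(\g)$ are integers, so $W(L)$ lies in $K(x)$ and
$$\sigma\big(W(L)\big)=(-x)^{d-1}\big(W_+(L)-W_-(L)\big).$$
The same holds for $M'$, with the same $\sigma$. So the two manifolds share the difference $W_+(L)-W_-(L)$ as well as
the sum.
\end{proof}

In particular, the lemma applies to the length of any generic geodesic of either manifold.

\section{The generic geodesics}

We first check that these really make a sound. When $p=0$ there is nothing to prove, since $\chi=1$.

\begin{lemma}\label{loud}
If $\g$ is generic then $\chi(\g)\ne0$, unless $2p=d$ and $\g$ reverses orientation.
\end{lemma}

\begin{proof}
Write $R_\g=(T^2-yT+1)S$, so that $H_\g=F_\e S$, and let $s_j$ be the coefficient of $T^j$ in $S$, taken to be zero
outside the range $0\le j\le 2r-2$. Since $S$ is a product of $r-1$ factors $T^2-2T\cos\theta+1$, we have
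$s_j=s_{2r-2-j}$, and in particular $s_r=s_{r-2}$.

Expanding $R_\g/(1-yT+T^2)$ in powers of $T$ expresses $s_j$ as a monic polynomial of degree $j$ in $y$, with
coefficients in $K$. But $y$ has degree at least $r$ over $K$, since $x$ has degree $2r$. So
$s_0,s_1,\dots,s_{r-1}$ are linearly independent over $K$.

We may suppose that $p\le d/2$, and must examine the coefficient of $T^p$ in $(T-1)F_\e S$. If $p<r$, it is $\pm s_p$
plus an integral combination of earlier $s_j$, and so is not zero. Otherwise $p=r$, and there are three cases:
$$
\begin{array}{l@{\qquad}l}
d=2r,\ \e=+1: & s_r-2s_{r-1}+s_{r-2}=2(s_{r-2}-s_{r-1});\\[2pt]
d=2r+1,\ \e=-1: & s_r-s_{r-1}-s_{r-2}+s_{r-3}=s_{r-3}-s_{r-1};\\[2pt]
d=2r,\ \e=-1: & s_{r-2}-s_r=0.
\end{array}
$$
The first two are non-zero, and the last is the stated exception.
\end{proof}

For a polynomial $P$, let $n(P)$ be the number of primitive geodesics of $M$ that have that polynomial. Let $a(P)$ be the
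sum of $1/k(\g)$ over all the geodesics of $M$ that have it, primitive or not.

\begin{lemma}\label{match}
Let $P$ be the polynomial of a generic geodesic of $M$ or $M'$. Then:
\begin{itemize}
\item[(a)] $a(P)=a'(P)$, unless $2p=d$ and the geodesic reverses orientation.
\item[(b)] $n(P)=n'(P)$, provided that $2p\ne d$ or that both manifolds are orientable.
\end{itemize}
\end{lemma}

\begin{proof}
Let $P=P_\g$, where $\g$ has length $L$ and sign $\e$, and let $\g_1$ be any element of either group with that length
and sign. Then $R_{\g_1}$ is a monic polynomial over $K$ of degree $2r$ that vanishes at $x=e^L$, so it is the minimal
polynomial $R_\g$ of $x$. Thus $P_{\g_1}=P$. All the terms of $W_\e(L)$ and $W'_\e(L)$ therefore have the same $\chi$
and the same $H$, and
$$W_\e(L)=a(P)\,\frac{\chi(\g)}{H_\g(x)},\qquad W'_\e(L)=a'(P)\,\frac{\chi(\g)}{H_\g(x)}.$$
Now (a) follows from Lemmas \ref{split} and \ref{loud}.

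For (b), we observe that if $\g_0$ lies in either group and $\g_0^k$ is generic, then so is $\g_0$. Indeed, the eigenvalue
$x_0$ of $\g_0$ has degree over $K$ at least that of $x_0^k$. This suffices if the two elements have the same value of $r$.
They could fail to do so only if $d$ were odd and their signs were $-1$ and $+1$ respectively; but then $x_0$ would have
degree at most $d-1$ while $x_0^k$ had degree $d+1$.

The polynomial $P_0$ of $\g_0$ determines that of $\g_0^k$, which we call $P_0^{(k)}$. Then
$$a(P)=n(P)+\sum_{k\ge2}\frac1k\sum_{P_0^{(k)}=P}n(P_0),$$
and similarly for $M'$. Every $P_0$ that contributes to either formula is generic and belongs to a shorter length. Only
finitely many lengths in the two manifolds lie below any given one, so (b) follows from (a) by induction on the length.
\end{proof}

It remains to show that few geodesics fail to be generic. This concerns one group at a time, say $\G$, and occupies
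the next two sections.

\section{The other geodesics: reduction modulo primes}

Let $\cQ$ be the set of primes $q\equiv3\pmod 4$ that do not divide $q_0$ and lie under a prime $\fq$ of $K$ with residue
field $\F_q$. We choose one such $\fq$ for each $q$. Complex conjugation fixes $K$ and moves $\sqrt{-1}$, so $\cQ$
contains almost all the primes that have it as a Frobenius element in the Galois closure of $K(\sqrt{-1})$. Hence $\cQ$
has positive density. We shall freely discard finitely many of its members.

Reduction modulo $\fq$ takes $\G$ into the finite group $\Or_q=\Or(f,\F_q)$. We recall some standard facts about this
group \cite[Ch.~2]{KL}. The determinant and the spinor norm map it onto a four-group, and the kernel $\Omega_q$ is
the image of $\Spin(f,\F_q)$. When $N$ is even, the form $f$ has {\it plus type} (is split) or {\it minus type} according
as $N/2$ is odd or even, since $-1$ is not a square in $\F_q$. For the same reason $\Omega_q$ does not contain $-1$. So for
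large $q$ in $\cQ$ the groups $\Omega_q$ are simple, and their orders increase with $q$.

Let $\G_1$ be the subgroup generated by the squares in $\G$. It is normal and of finite index, and its reduction lies in
$\Omega_q$.

\begin{lemma}\label{approx}
After finitely many primes have been discarded, $\G_1$ maps onto $\Omega_q$ for each $q$ in $\cQ$, and onto
$\Omega_q\times\Omega_{q'}$ for any two distinct ones. As $\Delta$ runs over the kernels of all these maps, the least
positive eigenvalue of $\Delta\backslash\HH^d$ on functions is bounded away from zero.
\end{lemma}

\begin{proof}
Since $\cO$ is a free $\Z[1/q_0]$-module, we can regard $\G_1$ as a group of larger matrices over $\Z[1/q_0]$. Let
${\mathbf H}$ be its Zariski closure in this guise, and ${\mathbf H}^0$ the identity component. Over $\C$, the group
${\mathbf H}$ lies in a product of copies of $\SO(f)$, one for each embedding of $K$. By Borel's density theorem
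\cite[Ch.~V]{Ra}, $\G_1$ is Zariski dense in $\SO(f)$, and therefore so are its Galois conjugates. So ${\mathbf H}^0$ maps
onto each factor. Its radical then has trivial image in each factor, which shows that ${\mathbf H}^0$ is semisimple.

Nori's strong approximation theorem \cite[\S5]{No} says that for all large $q$ the reduction of $\G_1$ modulo $q$
contains every element of order $q$ in ${\mathbf H}(\F_q)$. The projection ${\mathbf H}^0\to\SO(f)$ that belongs to the
given embedding of $K$ is defined over $K$. It splits on Lie algebras, by semisimplicity, and so the covering
$\Spin(f)\to\SO(f)$ lifts to a homomorphism $\Spin(f)\to{\mathbf H}^0$ over $K$. For large $q$ we can reduce these
maps modulo $\fq$. Since $\Spin(f,\F_q)$ is generated by elements of order $q$, we find that $\G_1$ maps onto $\Omega_q$.
It then maps onto $\Omega_q\times\Omega_{q'}$ by Goursat's lemma, these being non-isomorphic simple groups.

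The theorem of Salehi Golsefidy and Varj\'u \cite[Theorem 1]{SV} applies to any finitely generated group of matrices over
$\Z[1/q_0]$ whose Zariski closure has a perfect identity component. It says that the Cayley graphs of its reductions modulo
the square-free integers prime to $q_0$ form a family of expanders. Our groups $\G_1/\Delta$ are quotients of such
reductions, so their Cayley graphs are expanders too. By the theorem of Brooks and Burger \cite{Br}, \cite{Bu}, this is
equivalent to the stated bound for the corresponding covers of the closed manifold $\G_1\backslash\HH^d$.
\end{proof}

We also need a good supply of elements of $\Or_q$ whose polynomials forbid a given factorization.

\begin{lemma}\label{finite}
There is a constant $c>0$, depending only on $d$, with the following property. Let $q$ be a large prime in $\cQ$, let $C$ be
a coset of $\Omega_q$ in $\Or_q$, and let $0<j<2r$, where $r$ belongs to the determinant of $C$. Then for at least $c|C|$
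elements $g$ of $C$, the polynomial $R_g$ has no factor of degree $j$ over $\F_q$.
\end{lemma}

\begin{proof}
Let $\e$ be the determinant of $C$. We write $\F_q^N$ as an orthogonal sum $V_0\perp U$, where $U$ has dimension $2r$.
If $V_0\ne0$ we can and do choose $U$ to have minus type, since forms over $\F_q$ are classified by dimension and
discriminant. So $U$ has plus type only when $N=2r$ with $r$ odd, and then $r\ge3$. On $V_0$, which has dimension at
most 2, we fix an isometry $g_0$ with characteristic polynomial $F_\e$.

The Frobenius map acts on the $2r$ weights of a maximal torus of $\SO(U)$ as a signed permutation. Every signed
permutation with an even number of sign changes occurs when $U$ has plus type, and every one with an odd number when it has
minus type \cite[\S3.3]{Ca}. We can therefore choose a torus for which the cycles on the weights have the lengths
$$
\begin{array}{l@{\qquad}l}
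2r & \text{for minus type};\\
r,\ r & \text{for plus type, if } j\ne r;\\
2r-2,\ 2 & \text{for plus type, if } j=r.
\end{array}
$$
In no case does a union of cycles have size $j$. Let $A$ be the group of $\F_q$-points of this torus.

All but a proportion $O(1/q)$ of the elements $t$ of $A$ have $2r$ distinct eigenvalues, none of which can then be $\pm1$.
For such $t$ put $g=g_0\oplus t$. Then $R_g$ is the characteristic polynomial of $t$, whose irreducible factors have the
cycle lengths as their degrees. So it has no factor of degree $j$.

The inverse image of our torus in $\Spin(U)$ is a torus, so Lang's theorem shows that the spinor norm takes both its values
on $A$. Hence $g_0\oplus t$ lies in $C$ for exactly half the elements of $A$, and for large $q$ we obtain at least $|A|/4$
suitable elements $g$ in $C$. At most $2^rr!$ of them have any given characteristic polynomial.

The centralizer of each such $g$ in $\Or_q$ preserves $U$ and the eigenlines of $g_0$. It acts on $U$ by elements of $A$,
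and so has order at most $4|A|$. The conjugates of these elements $g$ all lie in $C$, and they number at least
$$\frac{|A|}{4\cdot 2^rr!}\cdot\frac{|\Or_q|}{4|A|}=\frac{|C|}{2^{r+2}\,r!}.\qedhere$$
\end{proof}

\section{The other geodesics: the sieve}

\begin{lemma}\label{sieve}
For some $\delta>0$, only $O(e^{(d-1-\delta)L})$ geodesics of $M$ of length at most $L$ are not generic.
\end{lemma}

\begin{proof}
Fix a point $o$ of $\HH^d$. Every geodesic of length at most $L$ is represented by an element $\g$ whose axis passes within
$\operatorname{diam}M$ of $o$, and which therefore moves $o$ through at most $\rho=L+2\operatorname{diam}M$. So it
suffices to count the non-generic elements with $\dist(o,\g o)\le\rho$.

We first show that the elements of $\G$ are evenly distributed modulo our primes. Let $B$ be an open ball about $o$,
of radius less than 1, whose images under $\G$ are disjoint. Give $\g$ the weight
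$$\omega(\g)=\vol\{(u,v)\in B\times\g B:\ \dist(u,v)\le\rho+2\},$$
which is never negative, and equals $(\vol B)^2$ when $\dist(o,\g o)\le\rho$.

Let $\Delta$ be one of the kernels in Lemma \ref{approx}, and let $E$ be the operator that integrates a function over the
ball of radius $\rho+2$ about each point of $\HH^d$. This operator acts on $L^2(\Delta\backslash\HH^d)$, where for any $g$
in $\G$ we have
$$\sum_{\g\in\Delta g}\omega(\g)=\langle E\,1_{gB},\,1_B\rangle.$$
Now $E$ multiplies the constants by the volume $V$ of that ball. It multiplies an eigenfunction with eigenvalue
$z(d-1-z)$ by the integral over the ball of the spherical function $\varphi_z$, whose value at radius $t$ is the mean of
$(\cosh t-\sinh t\cos\theta)^{-z}$ over all directions.

By Lemma \ref{approx} there is a fixed $s$ with $0<s<(d-1)/2$ such that we can take
$s\le\operatorname{Re}z\le(d-1)/2$ for every non-constant eigenfunction. For real $z$ the function $\varphi_z(t)$ is
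convex in $z$ and symmetric about $(d-1)/2$, whence
$$|\varphi_z(t)|\le\varphi_{\operatorname{Re}z}(t)\le\varphi_s(t)=O(e^{-st}).$$
So $E$ has norm $O(Ve^{-s\rho})$ on the functions of mean zero, and we obtain
\begin{equation}\label{equi}
\sum_{\g\in\Delta g}\omega(\g)=X\left(\frac1{[\G_1:\Delta]}+O(e^{-s\rho})\right),\qquad
X=\frac{V(\vol B)^2}{\vol(\G_1\backslash\HH^d)},
\end{equation}
uniformly in $\Delta$ and $g$. Here $X=O(e^{(d-1)\rho})$.

Now fix a coset $D$ of $\G_1$ in $\G$, and an integer $j$ with $0<j<2r$, where $r$ belongs to the common sign of the
elements of $D$. There are only finitely many such choices. Call an element $\g$ of $D$ {\it bad} if $R_\g$ has a monic
factor of degree $j$ over $K$. Every non-generic element is bad for one of our choices.

For $q$ in $\cQ$, let $I_q(\g)$ be 1 if the reduction of $R_\g$ modulo $\fq$ has no factor of degree $j$, and 0 if it has
one. The reduction of $D$ is a coset of $\Omega_q$, and the mean $\beta_q$ of $I_q$ on this coset is at least $c$, by
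Lemma \ref{finite}. On the other hand, a monic factor of $R_\g$ over $K$ has coefficients that are integral at $\fq$.
So $I_q(\g)=0$ for every $q$ when $\g$ is bad.

Let $J$ be the number of primes of $\cQ$ up to a bound $Y$, and put
$$Z(\g)=\sum_{q\le Y}\big(I_q(\g)-\beta_q\big),$$
so that $Z(\g)^2\ge c^2J^2$ for bad $\g$. Each term $(I_q-\beta_q)(I_{q'}-\beta_{q'})$ of $Z^2$ is at most 1 in absolute
value. It is constant on each of the cosets into which the corresponding kernel $\Delta$ divides $D$, and there are at most
$Y^{2N^2}$ of these. When $q\ne q'$, its mean over those cosets is zero, because $\G_1$ maps onto
$\Omega_q\times\Omega_{q'}$. So (\ref{equi}) gives
$$c^2J^2\sum_{\g\ \mathrm{bad}}\omega(\g)\ \le\ \sum_{\g\in D}\omega(\g)Z(\g)^2\ \le\
X\Big(J+O\big(J^2Y^{2N^2}e^{-s\rho}\big)\Big).$$

We take $Y=e^{s\rho/(2N^2+1)}$, so that $Y^{2N^2}e^{-s\rho}=1/Y$. Since $\cQ$ has positive density, $J$ exceeds a constant
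multiple of $Y/\log Y$ when $\rho$ is large. The bad elements with $\dist(o,\g o)\le\rho$ therefore number
$O(X\log Y/Y)$, which proves the lemma for any $\delta<s/(2N^2+1)$.
\end{proof}

\section{Orientability and the matching}

We can now prove the Theorem. Let $b(L)$ be the sum of $1/k(\g)$ over the generic orientation-preserving geodesics of $M$
of length at most $L$. By Lemma \ref{match}(a) we have $b(L)=b'(L)$, whatever the value of $p$.

The geodesics that are not generic, or not primitive, number only $o(\pi(L))$, by Lemma \ref{sieve} and the remark after
(\ref{cheb}). So applying (\ref{cheb}) to the quotient $\det\G$ gives
$$b(L)\sim\pi(L)\ \text{ if $M$ is orientable},\qquad b(L)\sim\tfrac12\pi(L)\ \text{ if it is not}.$$
The same holds for $M'$, and this proves (i).

Suppose next that $2p\ne d$, or that both manifolds are orientable. By Lemma \ref{match}(b), they have the same number of
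primitive geodesics with any given generic polynomial, and we pair these off in any way. Partners have the same length and
conjugate holonomies, and Lemma \ref{sieve}, applied to each manifold, bounds the number left over. This proves (ii).

Finally, let $\fa$ be a non-zero ideal of $\cO$, and let $G$ and $G'$ be the images of $\G$ and $\G'$ in
$\GL_N(\cO/\fa)$. Let $C$ and $C'$ consist of those of their elements that have a given characteristic polynomial.
Partners have equal polynomials over $\cO$, so one of them reduces into $C$ just when the other reduces into $C'$. The
geodesics without partners number $o(\pi(L))$, and so (\ref{cheb}) gives
$$\frac{|C|}{|G|}=\frac{|C'|}{|G'|},$$
which is (iii).\footnote{Suppose that $\G$ and $\G'$ are the inverse images of $G$ and $G'$ in a common lattice with
entries in $\cO$. Then $|G|=|G'|$, because the volume is audible, and so $|C|=|C'|$. This is Sunada's condition, with
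equality of characteristic polynomials in place of conjugacy.}

As for the Corollary, the first two heat invariants show that the two manifolds have the same dimension $d$ and volume, and
for $d\ge2$ the same curvature. If this is positive, they are both orientable when $d$ is odd. When $d$ is even each is a
sphere or a projective space, and the volume tells us which. If the curvature is zero we quote \cite[\S4]{RC}. If it is
negative we use \cite{DR} for $d=2$, and part (i) of the Theorem for $d\ge3$. In dimensions at most 5 the heat invariants
also detect constant curvature \cite{Ta}, which gives the last assertion.

\section*{Appendix: The trace formula}

Let $\lambda$ run over the eigenvalues of the Hodge Laplacian on the $p$-forms of a closed Riemannian manifold. We use
the following result of Duistermaat and Guillemin (\cite{DG}, Introduction and Theorem 4.5; the version for forms is
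recalled in \cite[\S4]{MRl}). The distribution $\sum e^{-it\sqrt\lambda}$ is smooth for $t>0$ away from the lengths of
closed geodesics. Suppose that $L$ is an isolated length and that the geodesics of that length are non-degenerate. Then the
leading singularity at $L$ is a simple pole, whose residue is a universal non-zero constant times
$$\sum_{\ell(\g)=L}i^{-\mu(\g)}\,\frac{L}{k(\g)}\,\frac{\tr\Lambda^p(h_\g)}{|\det(1-\Pi_\g)|^{1/2}}.$$
Here $\mu(\g)$ is the Morse index, $h_\g$ is parallel transport around the geodesic, and $\Pi_\g$ is its linear
Poincar\'e map.

In a hyperbolic manifold every index is zero, and $h_\g$ is conjugate to $1\oplus m$. The normal Jacobi fields are spanned
by parallel fields multiplied by $e^{t}$ and $e^{-t}$, so $\Pi_\g$ is conjugate to $xm\oplus x^{-1}m$. In particular every
geodesic is non-degenerate. Now
$$|\det(1-xm)|=H_\g(x),\qquad \det(1-x^{-1}m)=x^{1-d}H_\g(x),$$
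so that the sum above is $L\,x^{(d-1)/2}\,W(L)$, with $W(L)$ as in (\ref{W}). Hence the spectrum determines $W(L)$.

For functions the weights can also be found directly, by Selberg's method, and this confirms that orientation-reversing
geodesics need no separate treatment. In the upper half-space model we can take $\g$ to be $(u,h)\mapsto(xmu,xh)$. It
moves the point $(u,h)$ through a distance whose hyperbolic cosine is
$$\cosh\ell+\frac{|(1-xm)u|^2}{2xh^2}.$$
The slab $1\le h<e^{\ell/k}$ is a fundamental region for its centralizer. Write the heat kernel as a function $\kappa$ of
the hyperbolic cosine of the distance, integrate over the slab against $du\,dh/h^d$, and substitute
$v=(1-xm)u/(h\sqrt x)$. We find that the class of $\g$ contributes
$$\frac{\ell\,x^{(d-1)/2}}{k(\g)\,H_\g(x)}\int_{\R^{d-1}}\kappa\big(\cosh\ell+\tfrac12|v|^2\big)\,dv$$
to the heat trace, and the integral depends on $\g$ only through its length.

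\end{document}
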